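# Bi-measure sampling and the scaling limit of the minimal spanning arborescence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the arcs of the complete directed graph on $n$ vertices independent exponential or uniform weights, and consider the cheapest spanning tree oriented towards a fixed root. Locally, this tree is known to resemble the uniform spanning tree. We determine its global geometry. With distances divided by $\sqrt n$, it converges in the Gromov–Hausdorff–Prohorov topology to a compact random $\mathbb R$-tree, which we construct from two Poisson processes. The limit has Minkowski dimension two. As a rooted measured tree, its law is singular with respect to that of the Brownian continuum random tree. The proof splits the optimization problem into a sampling part and a pruning part.

**Résumé.** Nous montrons que l'arborescence couvrante minimale du graphe complet orienté, renormalisée par $\sqrt n$, converge vers un arbre réel compact de dimension deux. La loi de cet arbre enraciné et mesuré est singulière par rapport à celle de l'arbre brownien.

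## 1. Introduction and motivation

Let $V$ be a set of $n$ vertices with a root $\rho$, and give every arc $(u,v)$ an independent standard exponential weight. A *spanning arborescence* contains one outgoing arc for each $u\ne\rho$ and no cycle. Let $A_n$ be the one of least total weight. It can be computed by the contraction algorithm of Chu and Liu [CL65] and Edmonds [Edm67].

The global geometry of two related trees is well understood. The uniform spanning tree, rescaled by $n^{1/2}$, converges to the Brownian continuum random tree (CRT) [Ald91, Ald93]. The undirected minimal spanning tree, rescaled by $n^{1/3}$, converges to a tree of dimension three [ABGM17].

For $A_n$, the total weight was studied in [Han97, FT22], and a central limit theorem is given in [BFK26]. Ray and Sen [RS24] took up the geometry of minimal arborescences and introduced the loop contracting random walk. Recently, Bagchi and Ray [BR26] showed that $A_n$ looks locally like the uniform spanning tree. This leaves the problem of finding the scaling limit of $A_n$, and of deciding whether the resemblance persists on the global scale. We know of no earlier result on this problem.

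In the present paper we prove that $n^{-1/2}A_n$ converges to an explicit random tree (Theorem 3.6). We also show that a single sample of the limit can almost surely be told apart from the rooted Brownian CRT (Theorem 3.7).

Our construction parallels an idea of Löhr, Voisin and Winter [LVW15], whose terminology we adopt. They equip a tree with a finite *sampling measure* $\mu$ and a separate *pruning measure* $\nu$, which may be infinite on every open set. The measure $\nu$ is inspected only on subtrees spanned by finitely many samples from $\mu$, where Poisson pruning has a first cut point.

We show that the minimal arborescence has the same structure. The sets contracted by the algorithm are generated by $\mu$-samples alone, and the optimal tree leaves each set at the first point of an independent $\nu$-pruning. In the limit $\nu$ is infinite and there is no first point overall. The root appears as the limit of the first points of larger and larger sampled sets.

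Several ingredients are borrowed. The use of lack of memory in the algorithm, and the walk of Subsection 2.3, are in [RS24]. Comparison with a random mapping is classical for this model (see [Han97, FT22]). Poisson line-breaking is due to Aldous [Ald91], and the description of cuts as records to Janson [Jan06].

**Outline.** Section 2 represents $A_n$ by sampling and pruning, and compares it with a sampled subtree. Section 3 constructs the limit, proves convergence and studies the root. Section 4 treats other weight distributions and gives some consequences.

## 2. Arborescences, sampling and pruning

In this section we work on the finite graph. We recall the algorithm in Subsection 2.1, separate the two measures in Subsection 2.2, and derive the approximation bounds in Subsection 2.3. An arc $(u,v)$ has *tail* $u$ and *head* $v$. The letter $C$ denotes absolute constants.

### 2.1. The contraction algorithm

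Start with the family $\mathcal S$ of singletons $\{u\}$, $u\neq\rho$, all *untreated*. In each step, treat an untreated $S\in\mathcal S$ as follows. Among the arcs $(u,v)$ with $u\in S$ and $v\notin S$, let $e_S$ minimize the *reduced weight*
$$w(u,v)-\sum_{S'\in\mathcal S:\ u\in S'\subsetneq S}\lambda_{S'},$$
and let $\lambda_S$ be the minimum. If the arcs chosen by the maximal members of $\mathcal S$ now form a directed cycle through some of these members, add their union to $\mathcal S$ as an untreated member.

Any two members are nested or disjoint, so the algorithm stops after fewer than $2n$ steps. Members with at least two elements are called *blocks*. For a non-maximal $S$, let $S^+$ be the smallest member strictly containing it.

We define the *exit* $x_S\in S$, starting from the maximal members. If $S$ is not maximal and $x_{S^+}\in S$, put $x_S=x_{S^+}$ and discard $e_S$. Otherwise keep $e_S$ and let $x_S$ be its tail. The next lemma is classical [Edm67].

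**Lemma 2.1 (Output of the algorithm).** *For each $S\in\mathcal S$, the kept arcs $e_{S'}$ with $S'\subsetneq S$ form an arborescence on $S$ with root $x_S$. Moreover,*
$$w(u,v)\ge\sum_{S:\ u\in S,\ v\notin S}\lambda_S\tag{2.1}$$
*for all arcs, with equality for the kept ones. The kept arcs form a minimal spanning arborescence.*

*Proof.* A block $S$ is a cycle of smaller members. We discard the arc of the member containing $x_S$, and every other member is rooted at the tail of its own arc. This gives the first claim by induction. The arcs of the maximal members form no cycle, so the kept arcs form a spanning arborescence. It leaves each member exactly once.

For (2.1), consider the step treating the largest member which contains $u$ and not $v$. The same minimality shows inductively that all $\lambda_S$ are non-negative. Every spanning arborescence leaves each member at least once, and so weighs at least $\sum_S\lambda_S$. The kept arcs attain this bound. ∎

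### 2.2. Separating the two measures

Write $Y_S$ for the head of $e_S$. We always select the next untreated set by a rule which looks only at the heads drawn so far. Then $\mathcal S$ is a function of the heads.

**Proposition 2.2 (Bi-measure representation).** *Let $\mu,\nu$ be strictly positive measures on $V$, and let the weights $w(u,v)$ be independent and exponential with rates $\nu(u)\mu(v)$.*

1. *Given the earlier steps, $Y_S$ has law $\mu$ conditioned on $V\setminus S$, and $\lambda_S$ is exponential with rate $\nu(S)\mu(V\setminus S)$.*
2. *Let $(\theta_u)$ be independent exponential clocks with rates $\nu(u)$, independent of the heads. The joint law of the heads and the arborescence is unchanged if we put*
$$x_S=\operatorname*{argmin}_{u\in S}\theta_u\tag{2.2}$$
*and join each $u\ne\rho$ to $Y_S$, where $S$ is the largest member with $x_S=u$.*

*Proof.* When $S$ is treated, no arc leaving $S$ has been chosen before. All that is known about these arcs is that their reduced weights are positive. By lack of memory, the reduced weights are independent exponentials with the original rates. This gives (1). Since the rates factorize, it also shows that, given all heads, the tails of the $e_S$ are independent with laws $\nu(\cdot\mid S)$.

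Thus, going down from the maximal members, each member either inherits its exit or draws a fresh one from $\nu(\cdot\mid S)$. The variables (2.2) obey the same rule. Indeed, given the place and value of the smallest clock in a set, the other clocks exceed that value by independent exponentials with the original rates. Finally, $e_S$ is kept exactly if $S$ is the largest member with exit $x_S$. ∎

From now on we use this representation, with $\mu=\mu_n$ the uniform probability measure and $\nu(u)=n^{-1/2}$. Multiplying all weights by a constant does not change $A_n$.

Put $f(u)=Y_{\{u\}}$. The values $f(u)$ are independent and uniform on $V\setminus\{u\}$. Every block is closed under $f$, and the minimal blocks are cycles of $f$. Call a vertex *cut* if it is the exit of a block. A vertex $u\neq\rho$ which is not cut has parent $f(u)$ in $A_n$.

**Lemma 2.3 (Few cuts).** *The expected number of cut vertices is at most $(1+\log n)\log n$.*

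*Proof.* Given the heads, the expected number of distinct exits along a chain $S_1\subset\dots\subset S_p$ of blocks is
$$1+\sum_{i<p}\Big(1-\frac{|S_i|}{|S_{i+1}|}\Big)\le1+\log\frac{|S_p|}{|S_1|}.\tag{2.3}$$
Every block belongs to the chain above some cycle of $f$. The expected number of cycles is at most $\sum_{j=2}^n1/j\le\log n$. ∎

### 2.3. Approximation by a sampled subtree

We now fix the order of the steps. Begin with a fixed singleton. If the head just drawn is a new vertex, treat its singleton next. If it has been visited, a block is created, and we treat that block next. Once $\rho$ is drawn, continue by any fixed rule.

Number the vertices $1,2,\dots$ in the order in which their singletons are treated. Until $\rho$ is drawn, the maximal visited members are consecutive intervals. Each one except the last points to the first vertex of the next.

Fix $k$, and work on the event that $k$ blocks are created before $\rho$ is drawn. Let $\mathcal F$ be generated by the heads drawn up to the creation of the $k$-th block $B$. Let $W$ be the set of vertices visited by then, and put
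$$s=|W|,\qquad\beta=|B|.$$
The set $W$ is closed under $f$. Given $\mathcal F$, the values of $f$ outside $W$ are still independent and uniform. By Lemma 2.1, $B$ induces a subtree $A_n^{(k)}$ of $A_n$ with root $x_B$. This subtree is determined by $\mathcal F$ and the clocks in $B$.

**Lemma 2.4 (Distance to the subtree).** *Outside an event of probability $O(1/\log n)$, every vertex of $A_n$ is within graph distance*
$$C(\log n)^3\Big(\frac ns\log n+s-\beta\Big)$$
*of $B$.*

*Proof.* By Lemma 2.3 we may assume that there are at most $(\log n)^3$ cut vertices. A given vertex starts an $f$-path with $h$ distinct vertices outside $W\cup\{\rho\}$ with conditional probability at most $(1-s/n)^{h-1}$. Hence, except with probability $1/n$, all such paths have $h\le 2(n/s)\log n+2$.

A self-avoiding $f$-path which avoids $B$ has at most $s-\beta$ further vertices in $W$. The geodesic from a vertex to $B$ consists of at most two oriented paths, and the cut vertices split each of them into $f$-paths of this kind. ∎

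Let $\pi(u)$ be the first vertex of $W$ in the sequence $u,f(u),f(f(u)),\dots$, if there is one. Call $u$ *good* if $\pi(u)\in B$ and all earlier vertices of this sequence have clocks larger than $\min_B\theta$. Put
$$m=\mu_n\{u:u\text{ is not good}\},\qquad Z(G)=\mu_n\{u:\pi(u)\in G\}.$$

**Lemma 2.5 (Mass seen from the subtree).** *If $u$ is good, its path to the root in $A_n$ follows $f$ until $\pi(u)$. Furthermore,*
$$\mathbb E[m^2\mid\mathcal F]\le C\,\frac{(s-\beta)^2+n^2/s^2}{\beta^2}.\tag{2.4}$$
*If $G\subseteq W$ is determined by $\mathcal F$ and the clocks in $W$, then, conditionally on these,*
$$\mathbb E\,Z(G)\le\frac{|G|}s,\qquad\mathbb E\Big(Z(G)-\frac{|G|}s\Big)^2\le\frac{3n}{s^2}.\tag{2.5}$$

*Proof.* Let $v$ precede $\pi(u)$ on the $f$-path of a good vertex $u$. A block containing $v$ is closed under $f$, so it meets $B$. As $v\notin B$, it contains $B$. Its exit is therefore not $v$, which proves the first claim.

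Take independent uniform vertices $U_1,U_2$. Reveal the $f$-path of $U_1$ until it meets $W\cup\{\rho\}$ or itself. Do the same for $U_2$, stopping also on the first path. Let $L_i$ be the number of vertices before the endpoint, and put $L=L_1+L_2$.

Each draw falls in $W$ with probability at least $s/n$. So $L_i+1$ is dominated by a geometric variable of mean $n/s$. Given the two paths without their endpoints, the endpoints are independent. Each is uniform on a set containing $W$. These sets have at most $s+L_1+1$ and $s+L+1$ elements, respectively.

With $p=|G|/s$, it follows that
$$p\,(1-n/s^2)\le\mathbb E\,Z(G)\le p,\qquad\mathbb E\,Z(G)^2\le p^2+n/s^2,$$
where the last term bounds the probability that the second path ends on the first. This gives (2.5).

For (2.4), condition on $\mathcal F$ and the paths without their endpoints, and put $\eta=(s-\beta+L+1)/\beta$. Each endpoint misses $B$ with probability at most $\eta$. Each path carries a clock below $\min_B\theta$ with probability at most $\eta$, and both do so with probability at most $2L_1L_2/\beta^2$.

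Hence the probability that the paths merge and $U_1$ is not good is at most $2\eta^2$. The probability that they do not merge and neither vertex is good is at most $5\eta^2$. Averaging over $L$ gives (2.4). ∎

## 3. The continuum arborescence

In this section we pass to the limit. We construct finite trees from two Poisson processes in Subsection 3.1 and complete their union in Subsection 3.2. Convergence is proved in Subsection 3.3, and the comparison with the CRT in Subsection 3.4.

### 3.1. Finite trees from two Poisson processes

The *sampling process* is a Poisson process $(t_i,y_i)_{i\geq1}$ of unit intensity on $\{0<y<t\}$, with $t_1<t_2<\cdots$. Put $t_0=0$. The $k$-th *block*
$$B_k=[b_k,t_k]$$
is the component of $\bigcup_{i\le k}[y_i,t_i]$ which contains $t_k$. Blocks are nested or disjoint.

The *pruning process* $\Pi$ is an independent Poisson process of unit intensity on pairs (time, position) in $\mathbb R_+^2$. The *cut point* $x_k$ is the position of its earliest point in $B_k$. Two distinct cut points cannot both lie in both of their blocks. They are therefore separated by an endpoint of one of these blocks.

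Let $\Gamma_k$ be the event that
$$B_1\subseteq B_k,\qquad b_k\le k^{-1/2}\log k,\qquad\sqrt k<|B_k|\le t_k<2\sqrt k.$$
On $\Gamma_k$, the block $B_k$ contains all earlier blocks.

**Lemma 3.1 (Typical blocks).** *We have $\mathbb P(\Gamma_k^c)\le C/k$ and $\mathbb E[b_k^2;\Gamma_k]\le C/k$. The probability that two of the numbers $t_i,y_i$, $i\le k$, are within $at_k$ of each other is at most $Ck^2a$.*

*Proof.* The numbers $t_i^2/2$ form a standard Poisson process, and $(t_i,y_i)_{i\le k}$ has density $e^{-t_k^2/2}$. Hence, given $t_k$, the other $2k-1$ numbers are distributed as independent uniform points of $[0,t_k]$. The pairing of all $2k$ numbers is an independent uniform perfect matching. This gives the last claim.

If $B_1\not\subseteq B_k$, the $2i$ smallest numbers are matched among themselves for some $1\le i<k$. This has probability at most
$$\sum_{i=1}^{k-1}\binom ki\binom{2k}{2i}^{-1}\le\sum_{i=1}^{k-1}\binom ki^{-1}\le\frac Ck.$$
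Otherwise $b_k/t_k$ is the least of the $2k-1$ uniform variables. That minimum has second moment at most $k^{-2}$, and exceeds $(\log k)/(2k)$ with probability $O(1/k)$. Chebyshev's inequality for $t_k^2/2$ completes the proof. ∎

**Definition 3.2 (The tree $\mathcal T_k$).** Let $I=\{i:B_i\subseteq B_k\}$. Cut $B_k$ into closed segments at the points $t_i$ and $x_i$, $i\in I$. Cutting at $c$ creates a right end $c^-$ and a left end $c^+$; we put $t_k^-=t_k$. Then glue as follows.

1. For $i\in I$, glue $t_i^-$ to $y_i$.
2. For each of these cut points $x\ne x_k$, glue $x^-$ to $t_h^+$, where $h$ is the largest index in $I$ with $x_h=x$.

Equip the resulting space $\mathcal T_k$ with the path metric, the root $x_k^-$, and normalized Lebesgue measure $\mu^{(k)}$.

To compare this with Section 2, divide $\mathbb R_+$ into cells of length $n^{-1/2}$. Put $s_i=\lceil\sqrt n\,t_i\rceil$ and $z_i=\lceil\sqrt n\,y_i\rceil$. Call the grid *$k$-adapted* if the following hold.

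- The $2k$ cells with numbers $s_i,z_i$, $i\le k$, are distinct.
- For each $i\le k$, the earliest point of $\Pi$ in the union of the cells meeting $B_i$ lies in none of these $2k$ cells.

We say that the exploration *follows* $(s_i,z_i)_{i\le k}$ if its first $k$ blocks arise from the singletons $\{s_i\}$ drawing the heads $z_i$, and every other draw until then gives a new non-root vertex. We take as the clock of vertex $j$ the earliest time of $\Pi$ in cell $j$.

**Lemma 3.3 (Discretization).** *Almost surely each $\mathcal T_k$ is a tree, in which paths to the root traverse segments from left to right. If $B_k\subseteq B_l$, then $\mathcal T_k$ is a subtree of $\mathcal T_l$, and $x_k^-$ is its point closest to $x_l^-$.*

*If the grid is $k$-adapted and the exploration follows $(s_i,z_i)_{i\le k}$, then for each $i\le k$, rounding maps $\mathcal T_i$ onto $n^{-1/2}A_n^{(i)}$. It preserves the root and changes distances by at most $Ck/\sqrt n$.*

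*Proof.* Under the assumptions of the second part, the $i$-th discrete block consists of the cells meeting $B_i$, and its exit is the cell of $x_i$. Distinct cut points lie in distinct cells. By Proposition 2.2, the parents of the non-root vertices of $A_n^{(i)}$ are as follows:

- the parent of $s_h$ is $z_h$;
- the parent of a cut vertex is $s_h+1$, where the $h$-th block is the largest with that exit;
- the parent of any other vertex $j$ is $j+1$.

This is the gluing of Definition 3.2, if $c^+$ is sent to the vertex following the cell of $c$. A geodesic consists of $O(k)$ intervals, each rounded with error $O(n^{-1/2})$. This proves the second part.

Almost surely every sufficiently fine grid is $k$-adapted and describes a possible run of the algorithm. So Lemma 2.1 shows that $\mathcal T_k$ is a tree with the stated orientation. Finally, if a block containing $B_k$ has its cut point in $B_k$, that point is $x_k$. Larger blocks therefore do not alter the gluing inside $B_k$. ∎

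### 3.2. Compactness

By Lemma 3.1 and the Borel–Cantelli lemma, $\Gamma_{2^j}$ holds for all large $j$. The trees $\mathcal T_{2^j}$ then increase, and every $\mathcal T_k$ is contained in one of them. We call the completion $\mathcal A$ of their union the *continuum arborescence*. Write $d_{\rm H}$ for the Hausdorff distance.

**Proposition 3.4 (Compactness and dimension).** *Almost surely, for all large $k$ of the form $2^j$,*
$$d_{\rm H}(\mathcal T_k,\mathcal A)\le Ck^{-1/2}(\log k)^6.\tag{3.1}$$
*The space $\mathcal A$ is a compact $\mathbb R$-tree of Minkowski dimension two. The points $x_{2^j}^-$ converge to a point $\rho$, which we take as its root.*

*Proof.* Let $k=2^j$. We first count cut points. The block $B_i$ is minimal exactly if $y_i>t_{i-1}$, which has probability $1/(2i-1)$. By Lemma 3.1, the first $2k$ blocks all have length at least $k^{-3}t_{2k}$, except with probability $O(1/k)$.

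Formula (2.3) holds with lengths in place of cardinalities. On this event, the number $N$ of distinct cut points among $x_1,\dots,x_{2k}$ thus has expectation at most $Cj^2$. By Markov's inequality and the Borel–Cantelli lemma, $N\le j^4$ for large $j$.

Next, call $(t_{i-1},t_i]$ the $i$-th *branch*. Since $(t_i^2/2)$ is a Poisson process, $t_i\sim\sqrt{2i}$, and $t_i-t_{i-1}\le4i^{-1/2}\log i$ for large $i$. Let $p(i)\le i$ be the index of the branch containing $y_i$.

Given $(t_i)$, the $y_i$ are independent and uniform on $[0,t_i]$. If $t_k\ge t_{2k}/2$ and $k<i\le2k$, the event
$$i>p(i)>\dots>p^{2j}(i)>k$$
has conditional probability at most $2^{-2j}=k^{-2}$. Hence for large $j$ it occurs for no such $i$.

Consider an oriented path in $\mathcal T_{2k}\setminus\mathcal T_k$ which passes no cut point. It visits at most $2j$ branches in $(t_k,t_{2k}]$, and afterwards stays in $[0,b_k)$. Its length is at most $Cj^2k^{-1/2}$. The geodesic from a point of $\mathcal T_{2k}$ to $\mathcal T_k$ consists of at most $2(N+1)$ such paths. Therefore
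$$d_{\rm H}(\mathcal T_k,\mathcal T_{2k})\le Cj^6k^{-1/2}.$$
Summing gives (3.1) and compactness. By Lemma 3.3 the same bound holds for $d(x_k^-,x_{2k}^-)$, so the roots converge.

The tree $\mathcal T_k$ consists of at most $2k$ segments of total length at most $2\sqrt k$. It is covered by $4k$ sets of diameter at most $k^{-1/2}$. By (3.1), the upper Minkowski dimension is at most two.

Conversely, let $\delta=k^{-1/2}/12$. The points of $B_k$ at distance more than $\delta$ from all $t_i,y_i,x_i$, $i\le k$, have total length at least $\sqrt k/2$. The $\delta$-ball in $\mathcal T_k$ around such a point has length $2\delta$. So there are at least $3k$ points at mutual distances at least $\delta$, and the lower dimension is at least two. ∎

### 3.3. Convergence

**Lemma 3.5 (Coupling).** *Let $k_n=\lfloor n^{1/10}\rfloor$. We can couple $A_n$ with the two Poisson processes so that, with probability tending to one, the grid is $k_n$-adapted and the exploration follows $(s_i,z_i)_{i\le k_n}$.*

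*Proof.* Write $k=k_n$. By Lemma 3.1, with probability tending to one, $\Gamma_k$ holds and the numbers $t_i,y_i$, $i\leq k$, are at least $n^{-1/4}$ apart. Every block $B_i$, $i\le k$, then meets at least $n^{1/4}$ cells. The conditional probability that the grid is not adapted is at most $2k^2n^{-1/4}\to0$.

Fix distinct positive integers $s_i,z_i$ with $z_i<s_i$ and $s_1<\dots<s_k\le3\sqrt{nk}$. The exploration follows them with probability
$$(n-1)^{-k}\prod_{j=1}^{s_k-1}\frac{n-1-j}{n-c_j}.$$
Here $c_j$ is the size of the set which discovers vertex $j+1$. It equals one except for $k-1$ indices, where it is at most $s_k$. Since $ks_k/n$ and $s_k^3/n^2$ tend to zero, this probability is uniformly
$$n^{-k}\exp\big(-s_k^2/(2n)+o(1)\big).$$
Integrating the density $e^{-t_k^2/2}$ shows that the rounded sampling process takes these values with a probability of the same form. The two laws are thus at total variation distance $o(1)$. Couple them optimally and independently of $\Pi$. The clocks defined from $\Pi$ then have the law required in Proposition 2.2. ∎

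The rooted Gromov–Hausdorff–Prohorov distance is the infimum, over isometric embeddings into a common space, of the sum of the Hausdorff distance, the Prohorov distance $d_{\rm Pr}$ and the distance between the roots (see [ADH13]). From now on, distances in $A_n$ are divided by $\sqrt n$.

**Theorem 3.6 (Scaling limit).** *The measures $\mu^{(2^j)}$ converge in probability to a probability measure $\mu$ on $\mathcal A$. As $n\to\infty$,*
$$(A_n,\rho,\mu_n)\Longrightarrow(\mathcal A,\rho,\mu)$$
*in the rooted Gromov–Hausdorff–Prohorov topology.*

*Proof.* Use the coupling of Lemma 3.5, and let $k$ range over the powers of two. Call $X_{n,k}\geq0$ *negligible* if $\lim_k\limsup_n\mathbb P(X_{n,k}>\varepsilon)=0$ for all $\varepsilon>0$.

*Distances.* Apply Lemma 2.4 to the $k_n$-th block. With probability tending to one, it satisfies $s\ge\sqrt{nk_n}$ and $s-\beta\le\sqrt{n/k_n}\,\log n$. Hence $d_{\rm H}(A_n,A_n^{(k_n)})\to0$ in probability. By Lemma 3.3,
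$$h_{n,k}:=d_{\rm H}(A_n,A_n^{(k)})\le d_{\rm H}(\mathcal A,\mathcal T_k)+o_{\mathbb P}(1).$$
So $h_{n,k}$ is negligible. It also bounds the distance between the roots of $A_n$ and $A_n^{(k)}$.

*Measures.* Let $\mu_n^{(k)}$ be uniform on the $k$-th block $B$, and fix $\varepsilon>0$. Partition $B$, as a function of $A_n^{(k)}$, into the least possible number $R$ of sets $G_i$ of diameter at most $\varepsilon$.

For fixed $k$, with probability tending to one, $R$ is at most the number of sets of diameter $\varepsilon/2$ needed to cover $\mathcal A$. This bound is finite and does not depend on $k$.

By Lemma 2.5, a good vertex $u$ is within $h_{n,k}$ of $\pi(u)$. Therefore
$$d_{\rm Pr}(\mu_n,\mu_n^{(k)})\le\varepsilon+h_{n,k}+m+\Big(1-\frac\beta s\Big)+\sum_{i\le R}\Big|Z(G_i)-\frac{|G_i|}s\Big|.$$
As $n\to\infty$, we have $(s,\beta)/\sqrt n\to(t_k,|B_k|)$ in probability. By (2.4) and Lemma 3.1, both $m$ and $1-\beta/s$ are negligible. By (2.5), the last sum has conditional mean at most $R\sqrt{3n}/s$, so it is negligible too. Since $\varepsilon$ was arbitrary, $d_{\rm Pr}(\mu_n,\mu_n^{(k)})$ is negligible.

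*Conclusion.* For fixed $k$ and $l$, Lemma 3.3 gives
$$d_{\rm Pr}(\mu_n^{(k)},\mu_n^{(l)})\to d_{\rm Pr}(\mu^{(k)},\mu^{(l)})$$
in probability. Thus $(\mu^{(k)})$ is Cauchy in probability. As $\mathcal A$ is compact, it has a limit $\mu$.

We have shown that the Gromov–Hausdorff–Prohorov distance from $A_n$ to $A_n^{(k)}$ is negligible. The distance from $A_n^{(k)}$ to $\mathcal T_k$ tends to zero in probability as $n\to\infty$, and that from $\mathcal T_k$ to $\mathcal A$ does so as $k\to\infty$. The theorem follows. ∎

### 3.4. The neighbourhood of the root

For a rooted measured tree, put
$$q(r)=\mu^{\otimes2}\big\{(u,v):d(\rho,u)+d(\rho,v)-d(u,v)<2r\big\}.$$
This is the probability that two samples branch below height $r$. It is lower semicontinuous in the rooted Gromov–Hausdorff–Prohorov topology, by the Portmanteau theorem.

**Theorem 3.7 (Singularity).** *The quantity*
$$\limsup_{r\downarrow0}\frac{q(r)}{(r\log r)^2}$$
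*is almost surely finite for $\mathcal A$. It is almost surely infinite for every positive multiple of the Brownian CRT. In particular, these laws on rooted measured trees are mutually singular.*

*Proof.* A multiple of the CRT is coded by $ce$, where $e$ is a standard Brownian excursion [Ald93]. On $[0,1/2]$, the law of $e$ is absolutely continuous with respect to that of a three-dimensional Bessel process.

We use the test of Dvoretzky and Erdős [DE51], transferred to small times by time inversion. For an increasing function $\psi$ with $\int_0\psi(t)\,dt/t=\infty$, it says that the Bessel process falls below $\sqrt t\,\psi(t)$ at arbitrarily small times.

So for each $\varepsilon>0$ there are arbitrarily small $t$ with $ce(t)<r_t:=\varepsilon\sqrt t/\log(1/t)$. Points coded on opposite sides of $t$ branch below height $r_t$. Hence $q(r_t)\ge2t(1-t)$, whereas $(r_t\log r_t)^2\sim\varepsilon^2t/4$. This proves the claim for the CRT.

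For $\mathcal A$, fix a large $j$ and put
$$r=2^{-j},\qquad k=\lceil r^{-2}j^{-7/5}\rceil,\qquad l=\lceil r^{-2}j^{-7/10}\rceil.$$
For $i\in\{k,l\}$, let
$$N_i=\bigcup_{h\le i}\big([t_h,t_h+r]\cup[y_h,y_h+r]\big).$$
If $x_i\notin N_i$, then $[x_i-r,x_i]$ contains no $t_h$ or $y_h$ with $h\le i$, and hence no other cut point of $\mathcal T_i$. It is then an unbranched stem at the root of $\mathcal T_i$.

Let $E$ be the event that $x_k\in N_k$ and $x_l\in B_k\cup N_l$. Condition on the sampling process, and assume $\Gamma_k\cap\Gamma_l$. The position $x_k$ is independent of the earliest time of $\Pi$ in $B_k$ and of $\Pi$ outside $B_k$. These determine the second condition in $E$. Therefore
$$\mathbb P(E\cap\Gamma_k\cap\Gamma_l)\le\frac{2kr}{\sqrt k}\cdot\frac{2\sqrt k+2lr}{\sqrt l}\le Cj^{-21/20}.\tag{3.2}$$
On $\Gamma_k\cap\Gamma_l\setminus E$, either $\mathcal T_k$ has a stem longer than $r$, or its root is at distance more than $r$ from that of $\mathcal T_l$.

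Now keep $j$ fixed and let $n\to\infty$ in the coupling. Let $G$ consist of those vertices of the $k$-th block $B$ whose numbers lie in $(x_B-\lceil r\sqrt n\rceil,x_B]$. In either of the two cases, apart from probability $o(1)$, the paths from all vertices of $B\setminus G$ to $\rho$ share a vertex of height at least $r$. By Lemma 2.5, the function $q_n$ of $A_n$ then satisfies
$$q_n(r)\le2m+2Z(G).$$

Up to probability $o(1)$, the event $\Gamma_k$ agrees with its discrete counterpart, which belongs to $\mathcal F$. So (2.4), (2.5) and Lemma 3.1 give
$$\limsup_n\mathbb E[m^2;\Gamma_k]\le Ck^{-2},\qquad\limsup_n\mathbb E[Z(G);\Gamma_k]\le rk^{-1/2}.$$
By Markov's inequality and (3.2),
$$\limsup_n\mathbb P\big(q_n(r)>4r^2j^2\big)\le C\big(j^{-6/5}+j^{-13/10}+j^{-21/20}+k^{-1}\big).$$
Theorem 3.6 and lower semicontinuity give the same bound for $\mathcal A$. It is summable in $j$. The Borel–Cantelli lemma and the monotonicity of $q$ finish the proof. ∎

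**Remark 3.8 (The role of the root).** Theorem 3.7 concerns rooted trees. It makes no assertion about the laws obtained by forgetting the root.

## 4. Examples

In this section we extend Theorem 3.6 to other weights and record two consequences.

**Example 4.1 (Uniform and other weights).** Let the weights be independent and positive, with a common density satisfying $g(x)=g(0)+O(x^\alpha)$ as $x\downarrow0$, where $g(0)>0$ and $1/2<\alpha\le1$. This includes the uniform law on $[0,1]$. We show that the minimal arborescence can be coupled to equal $A_n$ with probability tending to one. Theorem 3.6 then holds for it, with the same limit.

By scaling, assume $g(0)=1$, and put $\delta=5(\log n)^2/n$. For standard exponential weights, Proposition 2.2 shows that each of the fewer than $2n$ variables $|S|(n-|S|)\lambda_S$ is conditionally standard exponential. With probability tending to one they are all at most $2\log n$. In that case, for large $n$ and every $u$,
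$$\sum_{S\ni u}\lambda_S\le2\log n\sum_{i=1}^{n-1}\frac1{i(n-i)}<\delta.$$
By (2.1), $A_n$ then uses only weights below $\delta$, and it is also minimal for the truncated weights $\min(w,\delta)$. It is therefore minimal for every weight array with the same truncation.

For one arc, the squared Hellinger distance between the two truncated laws is $O(\delta^{1+2\alpha})$. For the whole array it is $O(n^2\delta^{1+2\alpha})=o(1)$. So the truncated arrays can be coupled to agree with probability tending to one. ◊

**Example 4.2 (Height and diameter).** For these weights, the height and the diameter of the minimal arborescence, divided by $\sqrt n$, converge jointly in law to those of $\mathcal A$. Both limits are almost surely positive and finite. ◊

**Example 4.3 (Pruning the arborescence).** Replace the edges of $A_n$ by segments of length $n^{-1/2}$. Let cut points arrive at unit rate per unit length, and retain the component of the root.

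Adding the length measure is a continuous operation from the Gromov-weak to the leaf-sampling weak vague topology [LVW15, Proposition 2.25]. In the latter topology, the Skorohod law of the pruning process is continuous in its initial distribution [LVW15, Theorem 3.6]. Our Theorem 3.6 implies Gromov-weak convergence. Hence these processes converge to the pruning process of $\mathcal A$. ◊
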